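\documentclass[reqno]{amsart}
\usepackage{amssymb}

\let\eps=\varepsilon
\let\phi=\varphi
\def\C{\mathbb C}
\def\CP{\C{\mathrm P}}
\def\conj{\overline}
\def\p{\partial}
\def\dbar{\conj\partial}
\renewcommand{\Im}{\mathop{\mathrm{Im}}\nolimits}
\renewcommand{\Re}{\mathop{\mathrm{Re}}\nolimits}
\newcommand{\Jac}{\mathop{\mathrm{Jac}}\nolimits}
\newcommand{\num}[1]{\medskip\noindent{\bf #1.}}

\newtheorem*{thm}{Theorem}
\newtheorem*{cor}{Corollary}
\newtheorem*{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}

\begin{document}

\title{Note on smoothly bounded pseudoconvex domains with K\"ahler--Einstein Bergman metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Cheng--Yau conjecture is proved in all dimensions: a smoothly bounded
pseudoconvex domain in $\C^n$ with K\"ahler--Einstein Bergman metric is
biholomorphic to the ball. Neither finite type nor real analyticity is assumed.
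\end{abstract}

\maketitle

The purpose of this note is to remove strict pseudoconvexity from the
characterization of the ball due to Fu and Wong~\cite{FW}, Nemirovski and
Shafikov~\cite{NS}, and Huang and Xiao~\cite{HX}. Throughout, $n\ge2$,
``smooth'' means $C^\infty$, and $B\subset\C^n$ is the unit ball.

\num{1}
Let $K_D(z)$ be the Bergman kernel function of a domain $D\subset\C^n$
biholomorphic to a bounded one. The {\it Bergman metric\/} of~$D$ has the
K\"ahler form $i\p\dbar\log K_D$. The {\it Bergman invariant\/}
$$
J_D:=K_D^{-1}\det\bigl(\p_j\dbar_k\log K_D\bigr)
$$
is preserved by biholomorphic maps, and on the ball it is the constant
$$
c_n:=(n+1)^n\pi^n/n!\,.
$$

\num{2}
A real hypersurface is {\it spherical\/} at a point if it is CR diffeomorphic
near that point to an open piece of~$\p B$. Fu and Wong~\cite{FW} discovered that
the Einstein equation restricts Fefferman's expansion~\cite{Fe} of~$K_D$, and this
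eventually forces sphericity. We shall use two results of this kind. In both, $D$ is
a smoothly bounded pseudoconvex domain with K\"ahler--Einstein Bergman metric.
\begin{itemize}
\item[(A)] $J_D\equiv c_n$, and $\p D$ is spherical at each of its strictly
pseudoconvex points (Hsiao, Huang, and Li \cite[Thm.~2.9 and Lemma~3.2]{HHL};
see also \cite[\S2]{Yu}).
\item[(B)] If $D$ is strictly pseudoconvex, then it is biholomorphic to~$B$
(\cite{FW,NS} for $n=2$ and \cite{HX} for all~$n$).
\end{itemize}

\num{3}
Statement (B) was conjectured by Cheng~\cite{Che}. Yau~\cite{Ya} asked more generally
whether a bounded domain with complete K\"ahler--Einstein Bergman metric must be
homogeneous. For smoothly bounded domains his question is known as the
{\it Cheng--Yau conjecture\/} (see~\cite{HHL}), and we answer it affirmatively.

\begin{thm}
Let $D\Subset\C^n$ be a pseudoconvex domain with smooth boundary. The Bergman metric
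of~$D$ is K\"ahler--Einstein if and only if $D$ is biholomorphic to the ball.
\end{thm}

Ebenfelt and Ganguly \cite[Thm.~1.1]{EG} showed that an extremal Bergman metric on a
bounded pseudoconvex domain with a smooth strictly pseudoconvex boundary point is
K\"ahler--Einstein. So the curvature assumption can be relaxed.

\begin{cor}
A smoothly bounded pseudoconvex domain in $\C^n$ whose Bergman metric has constant
scalar curvature, or is merely extremal, is biholomorphic to the ball.
\end{cor}

\begin{rem}
The theorem was proved by Savale and Xiao~\cite{SX} for domains of finite type
in~$\C^2$, by Hsiao, Huang, and Li~\cite{HHL} for real analytic boundaries and for
convex domains of finite type, and by Yuan~\cite{Yu} for Reinhardt domains.
Weakly pseudoconvex $h$-extendible points were excluded in~\cite{HHL}, and
exponentially flat points by Jaiswal~\cite{Ja}. As far as we know, the general case
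was open even for $n=2$. Yau's question for domains with non-smooth boundary is not
settled here.
\end{rem}

The new ingredient is the following statement, which does not involve the Einstein equation.

\begin{prop}
Let $D\Subset\C^n$ be a pseudoconvex domain with smooth boundary that is spherical at
all its strictly pseudoconvex points. If $D$ is not strictly pseudoconvex, then
$\inf_D J_D<c_n$.
\end{prop}

\begin{proof}[Proof of the theorem]
If the Bergman metric is K\"ahler--Einstein, then $D$ is strictly pseudoconvex by (A)
and the proposition, and (B) applies. The converse is clear.
\end{proof}

The rest of the note proves the proposition. In \S4 we list model domains whose
appearance as limits of~$D$ implies $\inf J_D<c_n$. In \S5 we choose an extreme point
of the weakly pseudoconvex set and map the part of~$D$ on one side of it into the ball.
The Levi form degenerates on that side either polynomially (\S6) or faster
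(\S\S7--8), and each case produces one of the models. The letters $c$ and $C$ denote
positive constants that may change from line to line.

\num{4}
Let $X\subset\C^n$ be a convex domain containing no complex line. We call $X$ a
{\it limit\/} of~$D$ if for every compact $Q\subset X$ and every $R>0$ there are an
open set $V\subset D$ and an injective holomorphic map $\Psi:V\to X$ such that
$Q\subset\Psi(V)$ and $\{z\in V:|\Psi(z)|\le R\}$ is closed in~$D$.

\begin{lem}\label{loc}
If $D$ is pseudoconvex and biholomorphic to a bounded domain, and $X$ is a limit
of~$D$, then $\inf J_D\le\inf J_X$.
\end{lem}

\begin{proof}
We use the Donnelly--Fefferman estimate~\cite{DF} in the form given in~\cite{Bl}.
Let $v<0$ be plurisubharmonic on a pseudoconvex domain, let $\psi=-\log(-v)$, and let
$\theta\,\dbar\psi$ be a $\dbar$-closed $(0,1)$-form with locally bounded~$\theta$.
Then $\dbar u=\theta\,\dbar\psi$ has a solution with $\int|u|^2\le C\int|\theta|^2$,
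where $C$ is an absolute constant.

There are complex affine functions $l_1,\dots,l_n$ with independent differentials
such that $\Re l_k>1$ on~$X$. The function $v_0=-\sum\log|l_k|$ is negative and
pluriharmonic on~$X$ and tends to $-\infty$ at infinity. Take compact sets $Q_j$
exhausting~$X$ and radii $R_j$ such that $v_0<-j^3$ outside the ball of radius~$R_j$.
Let $\Psi_j:V_j\to X$ be the corresponding maps. Then $v_j=\max(v_0\circ\Psi_j,-j^3)$,
extended by the constant $-j^3$, is plurisubharmonic on~$D$.

Fix a smooth function $\chi$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.
For a holomorphic $L^2$ form $f$ of type $(n,0)$ on~$X$, the form
$\chi\bigl(\log(-v_j)/\log j\bigr)\Psi_j^*f$ is smooth on~$D$. By the estimate above,
it differs from a holomorphic form $f_j$ by $O(1/\log j)$ in~$L^2$. Thus
$\limsup\|f_j\|\le\|f\|$, and $(\Psi_j)_*f_j\to f$ locally uniformly.

Let $K_j$ be the Bergman kernel of $D$ transplanted by~$\Psi_j$. We have just shown that
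$\liminf K_j\ge K_X$. On the other hand, $K_j\le K_{\mathrm{int}\,Q_j}\to K_X$.
By Montel's theorem for the polarized kernels, $K_j\to K_X$ with all derivatives.
Hence $J_D\circ\Psi_j^{-1}\to J_X$.
\end{proof}

In coordinates $(y,y'',w)\in\C\times\C^{n-2}\times\C$, our models are
$$
X_m=\{\Im w>|y|^{2m}+|y''|^2\},\quad m=2,3,\dots,\qquad
X_{\exp}=\{\Im w>e^{\Re y}+|y''|^2\}.
$$

\begin{lem}\label{models}
$\inf J_X<c_n$ for each of these domains.
\end{lem}

\begin{proof}
We first recall the moment inequality used by Yuan~\cite{Yu}. Let $X$ be a bounded
complete Reinhardt domain of volume~$V$, rescaled so that $\int_X|z_k|^2=V$ for all~$k$.
Then $J_X(0)=V$, and the mean of $|z|^2$ over $X$ is~$n$. The mean over the centred ball
of the same volume is no larger, and equals $nR^2/(n+1)$, where $R$ is the radius.
So $R^2\le n+1$ and $J_X(0)\le c_n$. Equality requires $X$ to be that ball up to a null set.

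This applies to $X_m$, which is biholomorphic to $\{|y|^{2m}+|y''|^2+|w|^2<1\}$.
It also applies to $X_\infty=\{\Re y<0,\ \Im w>|y''|^2\}$, which is biholomorphic to the
product of a disc and a ball. Finally, $X_\infty$ is a limit of $X_{\exp}$: take
$\Psi=(y/k-\eps,y'',w)$ on the set $\{|\Psi|<R+1\}$, with $R$ large, then $\eps$ small,
and then $k$ large. It remains to apply Lemma~\ref{loc}.
\end{proof}

\num{5}
From now on $D$ satisfies the hypotheses of the proposition. Let $M=\p D$, and let
$E\subset M$ be the non-empty compact set of weakly pseudoconvex points. We first find
an exterior normal to $E$ that is non-characteristic in the sense of Bony~\cite{Bo}.

\begin{lem}\label{extreme}
There are affine coordinates $z=(z',w)$, $z'=(z_1,\dots,z_{n-1})$, centred at a point
of~$E$, such that $D=\{t>0\}$ near the origin, where
$$
t=\Im w-\phi(z',u),\qquad u=\Re w,\qquad \phi=O(|z|^2),
$$
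and such that $E$ lies in the closed ball $B_0=\{\Re z_1+2|z|^2\le0\}$.
\end{lem}

\begin{proof}
For a suitable centre $z_0$, the function $\Phi=|z-z_0|^2$ has a unique maximum point
$\xi_0$ on~$E$. Suppose that $d\Phi$ vanishes on the complex tangent space $H_{\xi_0}M$.
Let $Z$ be a tangential $(1,0)$ vector field such that $Z(\xi_0)\ne0$ is a null vector of
the Levi form. Then $Z\conj Z\Phi(\xi_0)=|Z|^2>0$. Indeed, the first order term of
$Z\conj Z$ at $\xi_0$ is complex tangential, and so annihilates~$\Phi$. Hence there is a
compactly supported real vector field~$Y$, complex tangential along~$M$, with
$Y^2\Phi(\xi_0)>0$.

For small $\eps>0$ the function $\Phi_\eps=\Phi+\eps Y\Phi$ is uniformly convex, and it
attains its maximum on $E$ at a point $\xi$ close to~$\xi_0$. Since
$\Phi_\eps(\xi)\ge\Phi_\eps(\xi_0)=\Phi(\xi_0)\ge\Phi(\xi)$, we have $Y\Phi(\xi)\ge0$.
Therefore $Y\Phi_\eps(\xi)>0$.

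In any case, some uniformly convex function attains its maximum on $E$ at a point~$\xi$
where its differential does not vanish on~$H_\xi M$. Take the $(1,0)$ part of this
differential as $z_1$, choose $w$ adapted to $T_\xi M$, and apply a homothety.
\end{proof}

The functions $t$ and $\Re z_1+2|z|^2$ have independent differentials at~$0$. So there is a
small neighbourhood $O$ of~$0$ such that $W=(O\cap D)\setminus B_0$ is simply connected.
Put $W^+=(O\cap\conj D)\setminus B_0$. The next lemma is a one-sided version of the
continuation of spherical structures in~\cite{NS1}.

\begin{lem}\label{develop}
There is a locally biholomorphic map $F:W\to B$ that extends to a smooth local
diffeomorphism $W^+\to\conj B$ taking $M\cap W^+$ into~$\p B$.
\end{lem}

\begin{proof}
Let $H$ be an open real half-space disjoint from~$B_0$, given by $\Re\zeta_1>0$ in some
affine coordinates~$\zeta$. We need a special case of Lupacciolu's theorem~\cite{Lup}:
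a function $f$ holomorphic in an inner neighbourhood of $M\cap H$ extends to $D\cap H$.

To see this, note that $H\setminus\conj D$ is connected. Otherwise it would have a
bounded component, and the maximum of $\Re\zeta_1+\eps|\zeta|^2$ on its closure would be
a strictly concave point of~$M$. Now take a cut-off function $\chi$ equal to $1$ near
$M\cap H$, extend $\dbar(\chi f)$ by zero, and solve $\dbar v=\dbar(\chi f)$ on $H$ by the
Cauchy transform in~$\zeta_n$. The solution vanishes for large~$|\zeta_1|$, hence near
$H\setminus D$. So $\chi f-v$ extends~$f$. Extensions to two half-spaces agree, because
every component of $D\cap H_1\cap H_2$ has boundary points on $M\cap H_1\cap H_2$.

Near each point of $M\setminus E$, the CR diffeomorphism to the sphere extends to a
biholomorphic map $G$ of a one-sided neighbourhood into~$B$, smooth up to the boundary.
By the Poincar\'e--Alexander theorem, $G$ is unique up to an automorphism of~$B$. The vector
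$Y=(\Jac G)^{-1/(n+1)}(1,G)$ has Wronskian $1$ and is unique up to a constant matrix in
$SU(1,n)$. Its components therefore form a basis of solutions of a system
$$
\p_j\p_kY=\sum\nolimits_l a_{jk}^l\,\p_lY+a_{jk}Y
$$
whose coefficients are single-valued and holomorphic in an inner neighbourhood of
$M\setminus E$. The coefficients extend to $D\setminus B_0$, and the integrability
conditions persist by the identity theorem. We obtain a local system $\mathcal S$ of
solutions, of rank $n+1$, on $D\setminus B_0$.

Near $M\setminus B_0$, the function $\Theta=|Y_0|^2-\sum_{k\ge1}|Y_k|^2$ is a section of
the local system $\mathcal S\otimes\conj{\mathcal S}$. On the Stein set $D\cap H$, the
associated holomorphic vector bundle is a subbundle of a trivial one. Hence this section
extends holomorphically, and it remains flat by the identity theorem. Thus $\Theta$ is
defined on $D\setminus B_0$ and is locally given by the same formula for some basis $Y$ of
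solutions. The map $[Y]$ to $\CP^n$ is locally biholomorphic.

Every point of $\CP^n\setminus B$ lies on a hyperplane disjoint from~$B$. So the set
$\{\Theta\le0\}$ contains a germ of a complex hypersurface through each of its points.
It also stays away from $M\cap H$. If it met $D\cap H$, the strictly plurisubharmonic
function $\Re\zeta_1+\eps|\zeta|^2$ would have a local maximum on it for small~$\eps$,
which is impossible. Hence $\Theta>0$, and we may take $F=[Y]$ on~$W$.
\end{proof}

We fix some notation. Write $1-|F|^2=at$, where $a>0$ is smooth on~$W^+$. Let $h$ be the
Levi form, i.\,e., the restriction of $-\p\dbar t$ to $\ker\p t$. We regard it as a
Hermitian form on the space $\C^{n-1}$ of the variables~$z'$. It depends only on $(z',u)$.
Let $L=|t_w|^2\det h$. Up to sign, this is the bordered determinant of~$t$, and the usual
transformation rule gives
\begin{equation}\label{jac}
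|\Jac F|^2=a^{n+1}L\quad\text{on }M\cap W^+.
\end{equation}
Put $x=\Re z_1+|z'|^2$ and, for a small $r>0$,
$$
\Pi=\{|z'|\le r,\ x>0,\ |u|\le3r,\ 0\le t\le3r\}\subset W^+.
$$
We may assume that $|\phi_u|\le1$ and $|\phi|\le r/2$ on~$\Pi$. A {\it slice\/} is the
intersection of $\Pi$ with a complex line $z'=\mathrm{const}$, and its {\it arc\/} is the
part where $t=0$. The {\it collar\/} is the part of $\Pi$ where $\max(|u|,t)\ge r$.
Two facts will be used repeatedly: $x$ is constant on slices, and the collar is
relatively compact in~$W^+$. Note also that $\conj\Pi\cap E=\{0\}$.

\num{6}
This section deals with the case of polynomial degeneration. It is a formal counterpart
of the argument in~\cite{HHL}, where the map to the sphere is extended across a real
analytic boundary by a theorem of Mir and Zaitsev~\cite{MZ} and a simplest branch point
is then selected. We assume that
\begin{equation}\label{poly}
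L\ge c\,x^N\quad\text{on }M\cap\Pi\quad\text{for some integer }N.
\end{equation}
Let $\varrho(\zeta)=\Im\zeta_n-|\zeta'|^2$ be the defining function of the Siegel domain.

\begin{lem}\label{formal}
There are a polynomial map $P:\C^n\to\C^n$ with $P(0)=0$ and a smooth function $\tilde a$
with $\tilde a(0)>0$ such that $\varrho\circ P=\tilde a\,t+O(|z|^{2N+3})$.
\end{lem}

\begin{proof}
On each slice, $1-|F|^2$ is superharmonic, and $e^{Ct}-1$ is subharmonic for large~$C$.
Comparing them on the arc and the collar, we get $1-|F|^2\ge ct$ on~$\Pi$. Now
(\ref{jac}), (\ref{poly}), and the minimum principle on slices give
$|\Jac F|^2\ge cx^N$ on~$\Pi$.

Consider the curve $\Gamma(w)=(-iw+bw^2,0,\dots,0,w)$, where $b>0$ is large. We have
$t\circ\Gamma=\Im w+O(|w|^2)$, with a constant independent of $b$ for $|w|\le1/b$.
It follows that $x\circ\Gamma\ge|w|^2$ on the closure of a small half-disc
$\Delta=\{|w|<\eps,\ t\circ\Gamma>0\}$. Change the coordinates $z'$ so that $\Gamma$ becomes
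the $w$-axis. By the Cauchy estimates, $F$, $1/\Jac F$, and all their derivatives restrict to
{\it tempered\/} functions on~$\Delta$, i.\,e., to holomorphic functions of growth
$O(t^{-C})$. These functions are smooth up to the arc $\gamma=\{t\circ\Gamma=0\}$ away from~$0$.

We claim that they have asymptotic Laurent expansions at~$0$. This is a form of the
reflection principle. Differentiating $1-|F|^2=at$, we find on $M\cap\Pi$ that
$$
\conj F_k=a\,b_k,\qquad b_k:=-\sum\nolimits_j \p_jt\,(dF)^{-1}_{jk},
\qquad b_0:=\sum\nolimits_k F_kb_k=1/a.
$$
Put $U=(U_0,\dots,U_n)=(1,F)/\Jac F$. By~(\ref{jac}), we have
$L\conj U_k=\Jac F\cdot b_0^nb_k$ for $0\le k\le n$. The right-hand side has the form
$\sum e_i\psi_i$, where the $e_i$ are smooth near $0\in M$ and the $\psi_i$ are polynomials in
$F$, $dF$, and $1/\Jac F$. The tangential fields $Z_k=\p_k-(\p_kt/t_w)\p_w$ satisfy
$\conj Z_k\psi_i=0$. Hence $L^{|\nu|+1}\conj{Z^\nu U}$ has the same form for every
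multi-index~$\nu$.

We show by induction on $|\nu|$ that $w^m\p_{z'}^\nu U|_\Delta$ is smooth up to $\gamma$
for some~$m$. The difference $Z^\nu U-\p_{z'}^\nu U$ involves only derivatives of lower
order in~$z'$, and $L|_\gamma$ vanishes to finite order at $0$ by~(\ref{poly}). So for
large~$m$,
$$
\conj{w^m\p_{z'}^\nu U}=\sum e_i\psi_i+e_0\quad\text{on }\gamma\setminus\{0\},
$$
with new smooth functions~$e_i$. Tempered functions have distributional boundary values.
After increasing $m$ to kill a distribution supported at~$0$, the identity holds on all
of~$\gamma$. The wave front sets of its two sides lie in opposite halves of $T^*\gamma$, so
both sides are smooth. This completes the induction. The expansion of $U_0|_\Delta$ is
non-zero because $\Jac F$ is tempered, and the claim follows.

We obtain a formal map $\hat F=\sum_{k\ge0}\hat F^{(k)}(z',w)$, where $\hat F^{(k)}$ is
homogeneous of degree $k$ in $z'$ with coefficients in $\C((w))^n$. It satisfies
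$|\hat F|^2=1$ formally on~$M$. Positivity now excludes poles, as in Chiappari's theorem on
meromorphic maps to spheres~\cite{Chi}. After a formal change of the variable~$w$, we may
assume that $M$ is given by $w=u+i\phi$, where every term of $\phi$ contains both $z'$ and
$\conj z'$ (normal coordinates, see \cite[\S4.2]{BER}). The part of bidegree $(k,k)$ in
$(z',\conj z')$ of $|\hat F(z',u+i\phi)|^2$ equals $|\hat F^{(k)}(z',u)|^2$ plus terms
involving only the $\hat F^{(l)}$ with $l<k$ and their derivatives. By induction,
$|\hat F^{(k)}(z',u)|^2$ has no pole in~$u$. Hence $\hat F^{(k)}$ has none.

Thus $\hat F$ is a formal power series and $1-|\hat F|^2=\hat a\,t$ formally. Here
$\hat a(0)>0$, since $1-|F|^2\ge ct$ on~$\Delta$. Return to the original coordinates,
compose $\hat F$ with a Cayley transform taking $\hat F(0)$ to~$0$, and let $P$ be the
Taylor polynomial of degree $2N+2$.
\end{proof}

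\begin{lem}\label{egg}
If\/ {\rm(\ref{poly})} holds, then $X_m$ is a limit of $D$ for some $m\ge2$.
\end{lem}

\begin{proof}
The hypersurface $M'=\{\varrho\circ P=0\}$ is within $O(|z|^{2N+3})$ of~$M$, and the bordered
determinants of $\varrho\circ P$ and $\tilde a\,t$ differ by $O(|z|^{2N+1})$. Hence
$\Jac P(0)=0$, and (\ref{poly}) implies that, for each $\eps>0$,
\begin{equation}\label{lower}
|\Jac P(z)|\ge c_\eps|z|^N\quad\text{for all small }z\in M'\text{ with }x(z)\ge\eps|z|^2.
\end{equation}
Since $dP_n(0)=\tilde a(0)\,dw$, we can take $P_n$ as a new coordinate~$w$. Then
$P=(f(z',w),w)$ and $M'=\{\Im w=|f|^2\}$.

The map $f(\cdot,0)$ has an isolated zero. Otherwise $M'$ would contain a complex curve
through $0$ in $\{f=0,\ w=0\}$. On that curve $\Jac P=0$, and it has small non-zero points with
$\Re z_1\ge0$, contrary to~(\ref{lower}).

Let $k\ge1$ be the corank of $\p_{z'}f(0)$. After a unitary change in the target, we have
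$f=(f',y'')$, where $f'$ has $k$ components and $\p_{z'}f'(0)=0$. Moreover, $(y,y'',w)$ are
local coordinates, where $y$ consists of $k$ of the variables~$z'$. On the submanifold
$\{y''=0\}$ we have $|y|\le|z'|\le C(|y|+|w|)$,
$$
|f'(y,0)|\le C|y|^2,\qquad |f'(y,w)-f'(y,0)|\le C|w|,
$$
and $\Jac P$ is a non-vanishing multiple of $\det\p_yf'$. The next three paragraphs take place
on this submanifold.

Suppose that $k\ge2$. For small $w\ne0$ put $s=|w|^{1/2}/2$. Over the ball of radius $2s$
in~$\C^k$, the map $f'(\cdot,w)$ is a branched covering of degree at least~$2$. The set
$\{|f'(y,0)|<s/2\}$ is connected, because each of its components contains a zero of
$f'(\cdot,0)$. This set contains the whole fibre of $f'(\cdot,w)$ over~$0$ and is mapped into the
ball of radius~$s$. Therefore the covering is not trivial over that ball, and so it has a critical
value there. The critical values form a hypersurface, which has positive dimension. Hence there
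is one of norm exactly~$s$.

Apply the curve selection lemma to the set $\{\det\p_yf'=0,\ 4|f'|^2=|w|\ne0\}$ and complexify.
We get a holomorphic curve through $0$ in $\{\Jac P=0\}$, with a parameter $\sigma$ such that
$$
w=\sigma^\ell,\qquad |f'|^2=\bigl(\tfrac14+O(|\sigma|)\bigr)|\sigma|^\ell .
$$
It meets $M'$ along real arcs tangent to the rays $\sin(\ell\arg\sigma)=1/4$. The angles between
consecutive rays are less than $2\pi/\ell$. Since $|f'|\le C(|y|^2+|w|)$, the order $\mu$ of
$z'(\sigma)$ is at most $\ell/4$, and $|z|\asymp|z'|\asymp|\sigma|^\mu$. If the order of
$z_1(\sigma)$ exceeds $2\mu$, then $x\ge c|z|^2$ on all of these arcs. Otherwise this order is at
most $\ell/2$. The leading term of $z_1(\sigma)$ then has positive real part in an open sector of
angle at least $2\pi/\ell$, and $x\ge c|z|^2$ on an arc in this sector. Both cases
contradict~(\ref{lower}).

So $k=1$, and after rescaling $y$ we have $f'(y,0)=y^m+\dotsb$ with $m\ge2$. Take small $y\ne0$
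such that $\Re z_1\ge0$ at the point $(y,0,0)$. There is a point $(y,0,is)\in M'$ with
$s=O(|y|^{2m})$. At this point $x\ge c|z|^2$ and $\Jac P=O(|y|^{m-1})$. Thus $m\le N+1$
by~(\ref{lower}).

Finally, let $\Psi_s=(s^{-1/2m}y,\,s^{-1/2}y'',\,s^{-1}w)$. Since $2N+3>2m$, we have
$$
s^{-1}(\tilde a\,t)\circ\Psi_s^{-1}\longrightarrow\Im w-|y|^{2m}-|y''|^2\quad\text{as }s\to0,
$$
uniformly on compact subsets of~$\C^n$. The maps $\Psi=\Psi_s+(0,0,i\eps)$ on
$D\cap\{|\Psi|<R+1\}$, with $R$ large, then $\eps$ small, and then $s$ small, show that $X_m$ is a
limit of~$D$.
\end{proof}

\num{7}
When (\ref{poly}) fails, we need estimates on $F$ that withstand arbitrarily fast degeneration of
the Levi form. They say that slices are almost geodesic near the boundary, and were suggested by
Lempert's theory of stationary discs~\cite{Le}.

Let $g$ be the pull-back by $F$ of the metric $-\p\dbar\log(1-|\zeta|^2)$, and let $\|\cdot\|$ denote
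$g$-norms. Put $T=\p/\p w$. For a covector $\beta=\sum_{k<n}\beta_k\,dz_k$, let $|\beta|_h$ be its
norm dual to~$h$. Let $\lambda=\lambda(z')$ be the minimum of the least eigenvalue of $h$ over the
arc of a slice. The constants in this section do not depend on the slice.

\begin{lem}\label{est}
At the points of\/ $\Pi$ with $|u|\le r$ and $0<t\le r$, we have
\begin{itemize}
\item[(a)] $t\|T\|\le(1+Ct)|t_w|$;
\item[(b)] $\|\p t\|\le\bigl(1+C\sqrt{t/\lambda}\,\bigr)t$;
\item[(c)] $\|\beta\|^2\le\bigl(1+C\sqrt t\,\bigr)\,t\max_{|u|\le3r}|\beta|_h^2$;
\item[(d)] $\|\beta\|^2\ge\bigl(1-C\sqrt{t/\lambda}\,\bigr)\,t\,|\beta|_h^2$.
\end{itemize}
\end{lem}

\begin{proof}
We begin with a maximum principle. Let $w_0$ be a point of the arc with $|\Re w_0|\le r$, and let $f$
be continuous on the slice. Suppose that, for some $A>0$,
\begin{itemize}
\item[(i)] $f\le A|w-w_0|^{1/2}$ on the arc and on the set where $\max(|u|,t)\ge2r$;
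\item[(ii)] at every other point, $f$ exceeds its mean over the circle of radius $t/4$ about that point
by at most $A\sqrt t$.
\end{itemize}
Then $f\le CA|w-w_0|^{1/2}$ on the slice. In particular, $f\le CA\sqrt t$ where $u=\Re w_0$.

Indeed, the harmonic function $\eta=\Re(-i(w-w_0))^{1/2}$ is comparable to $|w-w_0|^{1/2}$ on the slice,
because $|\phi_u|\le1$. Also $(\sqrt t)_{w\conj w}\le-ct^{-3/2}$ if $r$ is small. So for large $C$ the
function $f-CA(\eta+\sqrt t)$ cannot have a positive maximum. Note that (ii) holds, with $A$ replaced
by $CA$, whenever $f_{w\conj w}\ge-At^{-3/2}$.

Next, $g=-\p\dbar\log t-\p\dbar\log a$. Hence, locally uniformly on $W^+$ as $t\to0$,
\begin{equation}\label{bdry}
\begin{gathered}
t^2\|T\|^2=|t_w|^2+O(t),\qquad \|\p t\|/t=1+O(\sqrt t),\\
\|\beta\|^2/t\to|\beta|_h^2,\qquad t^3\|v\wedge T\|^2\to|t_w|^2h(v,v)
\end{gathered}
\end{equation}
for constant vectors $v=\sum_{k<n}v_k\p_k$. By compactness, (a), (b), and the bound
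$\|\beta\|^2\le Ct|\beta|^2$ hold on the collar.

At the centre of the ball, the metric has the expansion
$\|v\|^2=|v|^2(1+|\zeta|^2)+|\langle v,\zeta\rangle|^2+O(|\zeta|^4)$. Consequently, for any non-zero
constant covector $\theta$ on~$\C^n$, we have on the slice
\begin{equation}\label{curv}
\bigl(\log\|\theta\|^2\bigr)_{w\conj w}\ge-\|T\|^2-\frac{|\theta(T)|^2}{\|\theta\|^2},\qquad
\bigl(\log\|v\wedge T\|^2\bigr)_{w\conj w}\ge3\|T\|^2 .
\end{equation}

Inequality (a) is the Schwarz lemma for $F$ on discs of a fixed radius tangent to the arc from inside.
It gives
\begin{equation}\label{schwarz}
(-\log t)_{w\conj w}\ge\|T\|^2-C/t.
\end{equation}

For (c), let $f=\log(\|\beta\|^2/t)-\log\max|\beta|_h^2$. Since $\beta(T)=0$, we have
$f_{w\conj w}\ge-C/t$ by (\ref{curv}) and~(\ref{schwarz}). Also $f\le0$ on the arc and $f\le C$ on
the collar. The maximum principle with $A=C$ gives~(c). In particular,
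$\|dz_k\|^2\le Ct/\lambda$ on the whole slice for $k<n$.

For (b), put $\tilde t=t\exp(C_0\sqrt t)$, with $C_0$ so large that
$(-\log\tilde t)_{w\conj w}\ge\|T\|^2$. By~(\ref{curv}), the function $\|\theta\|/\tilde t$ is
subharmonic for every constant covector~$\theta$. Let
$$
\alpha=\p t/t_w=dw+\sum\nolimits_{k<n}(\p_kt/t_w)\,dz_k .
$$
On a circle of radius $t/4$, the covector $\alpha$ differs from its value at the centre by a
combination of the $dz_k$ with coefficients $O(t)$. Therefore
$f=\|\alpha\|/\tilde t-|t_w(w_0)|^{-1}$ satisfies (ii) with $A=C\lambda^{-1/2}$. It satisfies (i)
by~(\ref{bdry}). Since $t_w$ does not depend on $\Im w$, this proves~(b).

For (d), observe that (b) gives
$$
\|T\|^2\ge|t_w|^2/\|\p t\|^2\ge\bigl(1-C\sqrt{t/\lambda}\,\bigr)|t_w|^2/t^2 .
$$
Take a unit vector $v$, and let $f$ be $\log(t^3\|v\wedge T\|^2)$ minus its value at~$w_0$. By
(\ref{curv}) and the last inequality, $f_{w\conj w}\ge-C\lambda^{-1/2}t^{-3/2}$. On the arc,
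$f\le\log(1+C|w-w_0|/\lambda)$, because $h$ is Lipschitz and $h(v,v)\ge\lambda$. On the collar,
$f\le\log(C/\lambda)$. So the maximum principle applies with $A=C\lambda^{-1/2}$ and yields
$$
t^3\|v\wedge T\|^2\le|t_w|^2h(v,v)\exp\bigl(C\sqrt{t/\lambda}\,\bigr).
$$
Since $\beta(T)=0$, we have $\|\beta\|\ge|\beta(v)|\,\|T\|/\|v\wedge T\|$. Maximizing over $v$
gives~(d).
\end{proof}

\num{8}
The remaining case is handled by rescaling at points chosen as in Zalcman's lemma~\cite{Za}.

\begin{lem}\label{flat}
If\/ {\rm(\ref{poly})} fails for every $N$, then $X_{\exp}$ is a limit of~$D$.
\end{lem}

\begin{proof}
{\it Choice of scales.}
Let $\lambda_0$ be the least eigenvalue of~$h$. By assumption, $x^N/\lambda_0$ is unbounded on
$M\cap\Pi$ for every~$N$. For $j\ge3$ and $\eps_j>0$, put $s=x-\eps_j$ and $\tau=s/j$, and define
$$
S_j=\max\frac{s^j\,|2\p x|_h^2}{\tau^2},\qquad S_j^*=\max\frac{s^j}{\tau\lambda_0},
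$$
the maxima being taken over $M\cap\Pi\cap\{s>0\}$. Choose $\eps_j$ so small that $S_j^*\ge j^3$.
Along a subsequence, one of the following holds:
$$
\text{(I)}\quad S_j^*/S_j\to0;\qquad\qquad\text{(II)}\quad S_j\le CS_j^*.
$$
Let $\Sigma_j$ be $S_j$ in case (I) and $S_j^*$ in case~(II), and let $\xi_j$ be a point where this
maximum is attained. Put $\tau_j=\tau(\xi_j)$ and $\delta_j=s(\xi_j)^j/\Sigma_j$. Then
$\tau_j\to0$ and $\delta_j\to0$. In both cases $\lambda_0(\xi_j)\le C/j$, so $\xi_j\to0$.

Introduce the rescaled objects
$$
p=\frac{2\,\p x|_{\xi_j}(z'-\xi_j')}{\tau_j},\qquad q=\frac{z'-\xi_j'}{\sqrt{\tau_j}},\qquad
t_j=\frac t{\delta_j},\qquad T_j=\delta_jT,
$$
and put $\omega=\Re p+|q|^2$. Then $x-x(\xi_j)=\tau_j\omega$, so $s/s(\xi_j)=1+\omega/j$. Also
$2\p x/\tau_j=dp+2\,\conj q\cdot dq$.

Consider sets on which $|p|$, $|q|$, and $t_j$ are bounded and $z\to0$. There
$(s/s(\xi_j))^j=e^\omega+o(1)$ and $\tau/\tau_j\to1$. By the definition of $S_j^*$, we have
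$t/\lambda=O(\tau_j)$. Since $t_w\to1/(2i)$, Lemma~\ref{est} gives, uniformly on such sets,
\begin{equation}\label{eik}
\p t_j(T_j)=\frac1{2i}+o(1),\qquad \|\p t_j\|\le(1+o(1))\,t_j,\qquad
\|T_j\|\le\frac{1+o(1)}{2t_j},
\end{equation}
\begin{equation}\label{prof}
\begin{aligned}
\|dp+2\,\conj q\cdot dq\|^2&\le(1+o(1))\,(S_j/\Sigma_j)\,t_je^{-\omega},\\
\|dq\|^2&\le(1+o(1))\,(S_j^*/\Sigma_j)\,t_je^{-\omega}.
\end{aligned}
\end{equation}
Here $\|dq\|$ is the operator norm. By Lemma~\ref{est}(d), at the point
$z^j=\xi_j+(0,i\delta_j)$ the first inequality in (\ref{prof}) is an asymptotic equality in case~(I),
and the second one is in case~(II).

{\it Passage to the limit.}
Let $F_j:W\to\{\varrho>0\}$ be the composition of $F$ with a biholomorphism of $B$ onto the Siegel
domain such that $F_j(z^j)=(0,i)$. It is a local isometry from $g$ to $-\p\dbar\log\varrho$. By
(\ref{eik}) and~(\ref{prof}), the differentials of $\log t_j$, $p$, and $q$ are bounded on the sets above.
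The norms of $dz'$ and $\p t$, and hence that of $dw$, tend to zero there. Paths of small $g$-length
therefore stay in a compact subset of $W\cap\Pi$ for each large~$j$, and path lifting gives the following.
\begin{itemize}
\item[$(*)$] At points tending to $0$ where $|p|$, $|q|$, and $|\log t_j|$ are at most $R$, the local inverse
of $F_j$ is defined for large $j$ on a hyperbolic ball whose radius depends only on~$R$. On the image of this
ball the same quantities are at most $R+1$, and $z\to0$.
\end{itemize}

Use this inverse at $z^j$ to transplant everything to a fixed ball about $(0,i)$. Along a subsequence, $p$, $q$,
and $T_j$ converge to holomorphic limits, denoted by $p$, $q$, and $T_\infty$, and $t_j$ converges to a positive
function $t_\infty$. By~(\ref{eik}), the Cauchy--Schwarz inequality for $\p t_j(T_j)$ is an asymptotic equality.
Hence the derivatives of $t_j$ converge too, and $V=1/t_\infty$ satisfies
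$$
\p V=2i\,g(\,\cdot\,,T_\infty),\qquad \|\p V\|=V .
$$
So $V$ is real analytic, and $\nabla_k\nabla_lV=0$ because $T_\infty$ is holomorphic.

In the ball model, the last equation says that $\p_k\p_l\bigl((1-|\zeta|^2)V\bigr)=0$. Thus
$V=\langle\Lambda Y,Y\rangle/\langle Y,Y\rangle$, where $Y=(1,\zeta)$, the form
$\langle\,,\rangle$ has signature $(1,n)$, and $\Lambda$ is self-adjoint with respect to it. One has
$\|\p V\|^2=V^2-\langle\Lambda Y,\Lambda Y\rangle/\langle Y,Y\rangle$; by invariance it suffices to check this at
$\zeta=0$. The range of $\Lambda$ is therefore a null line, and $V=|\langle Y,e\rangle|^2/\langle Y,Y\rangle$ for a
null vector~$e$. After composing the $F_j$ with an automorphism fixing $(0,i)$, we get
$$
t_\infty=\varrho,\qquad T_\infty=\p/\p\zeta_n .
$$
As $T_jp=T_jq=0$, the limits $p$ and $q$ depend only on~$\zeta'$. For covectors in these variables, the squared
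hyperbolic norm is $\varrho$ times the squared Euclidean norm.

In case (II), it follows from (\ref{prof}) that
$$
\log|dq|^2+\Re p+|q|^2\le0,
$$
with equality at $\zeta'=0$. All three terms are plurisubharmonic. So their sum is constant and $|q|^2$ is
pluriharmonic. Then $q$ is constant, which contradicts $|dq(0)|=1$. Hence case (II) does not occur.

In case (I), we get $q\equiv0$ and $|e^{p/2}dp|\le1$, with equality at $\zeta'=0$. By the maximum principle,
$d(2e^{p/2})$ is a constant unit covector. Composing the $F_j$ with a unitary map of $\zeta'$ and a Heisenberg
translation, both of which preserve~$\varrho$, we arrange that $\zeta_1=e^{y/2}$, where $y=p+\log4$.

{\it The global chart.}
The map $\sigma(y,y'',w)=(e^{y/2},y'',w)$ is the universal covering of $\{\varrho>0,\ \zeta_1\ne0\}$ by $X_{\exp}$,
and $\varrho\circ\sigma$ is the defining function of $X_{\exp}$. Near a base point of $X_{\exp}$ we have constructed
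holomorphic maps $G_j$ into $W$ such that $G_j\to0$ and
\begin{equation}\label{chart}
F_j\circ G_j=\sigma,\qquad t_j\circ G_j\to\varrho\circ\sigma,\qquad
p\circ G_j\to y-\log4,\qquad q\circ G_j\to0 .
\end{equation}
For large $j$, these maps continue to any given compact convex subset of $X_{\exp}$, and (\ref{chart}) persists.
Indeed, the limits in (\ref{chart}) are bounded on that subset, so $(*)$ lets us continue by steps of a fixed size.
On each new ball, all subsequential limits are real analytic by the argument above, and are therefore given by the
same formulas. By~(\ref{chart}), the composition of $G_j$ with $(p+\log4,F_{j,2},\dots,F_{j,n})$ tends to the
identity. Hence $G_j$ is injective on any given compact set for large~$j$.

Now let a compact set $Q\subset X_{\exp}$ and $R>0$ be given. We may assume that $Q$ lies in the ball of radius~$R$.
Choose $\eps>0$ such that $\varrho\circ\sigma>2\eps$ on~$Q$, and let
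$$
X'=\{\zeta:\varrho\circ\sigma(\zeta)>\eps/2,\ |\zeta|<R+1\}\Subset X_{\exp}.
$$
Fix $j$ so large that $G_j$ is injective and $|t_j\circ G_j-\varrho\circ\sigma|<\eps/4$ on~$\conj{X'}$. On the open
set of points $z\in D$ with $z+(0,i\eps\delta_j)\in G_j(X')$, define
$$
\Psi(z)=G_j^{-1}\bigl(z+(0,i\eps\delta_j)\bigr).
$$
The image of $\Psi$ is $X'\cap\{t_j\circ G_j>\eps\}$, which contains~$Q$. On this image
$\varrho\circ\sigma>3\eps/4$, so the set $\{|\Psi|\le R\}$ is closed in~$D$. Thus $X_{\exp}$ is a limit of~$D$.
\end{proof}

\begin{proof}[Proof of the proposition]
By Lemmas \ref{egg} and~\ref{flat}, one of the domains $X_m$, $m\ge2$, or $X_{\exp}$ is a limit of~$D$.
Lemmas \ref{loc} and~\ref{models} now give $\inf J_D<c_n$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BER} M.~S.~Baouendi, P.~Ebenfelt, L.~P.~Rothschild, {\it Real submanifolds in complex space and their
mappings}, Princeton Univ. Press, 1999.

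\bibitem{Bl} Z.~B\l ocki, {\it The Bergman metric and the pluricomplex Green function}, Trans. Amer. Math. Soc.
{\bf 357} (2005), 2613--2625.

\bibitem{Bo} J.-M.~Bony, {\it Principe du maximum, in\'egalit\'e de Harnack et unicit\'e du probl\`eme de Cauchy
pour les op\'erateurs elliptiques d\'eg\'en\'er\'es}, Ann. Inst. Fourier {\bf 19} (1969), 277--304.

\bibitem{Che} S.-Y.~Cheng, {\it Open problems}, Conference on nonlinear problems in geometry (Katata, 1979),
Tohoku University, 1979.

\bibitem{Chi} S.~Chiappari, {\it Holomorphic extension of proper meromorphic mappings}, Michigan Math. J.
{\bf 38} (1991), 167--174.

\bibitem{DF} H.~Donnelly, C.~Fefferman, {\it $L^2$-cohomology and index theorem for the Bergman metric},
Ann. of Math. {\bf 118} (1983), 593--618.

\bibitem{EG} P.~Ebenfelt, S.~Ganguly, {\it Rigidity of extremal and cscK Bergman metrics on pseudoconvex domains},
arXiv:2610.04590.

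\bibitem{Fe} C.~Fefferman, {\it The Bergman kernel and biholomorphic mappings of pseudoconvex domains},
Invent. Math. {\bf 26} (1974), 1--65.

\bibitem{FW} S.~Fu, B.~Wong, {\it On strictly pseudoconvex domains with K\"ahler--Einstein Bergman metrics},
Math. Res. Lett. {\bf 4} (1997), 697--703.

\bibitem{HHL} C.-Y.~Hsiao, X.~Huang, X.~Li, {\it Localization of Bergman kernels and the Cheng--Yau conjecture on
real analytic pseudoconvex domains}, arXiv:2604.05542.

\bibitem{HX} X.~Huang, M.~Xiao, {\it Bergman--Einstein metrics, a generalization of Kerner's theorem and Stein
spaces with spherical boundaries}, J. Reine Angew. Math. {\bf 770} (2021), 183--203.

\bibitem{Ja} R.~S.~Jaiswal, {\it On the Bergman metric near exponentially flat infinite type boundary points},
arXiv:2607.24444.

\bibitem{Le} L.~Lempert, {\it La m\'etrique de Kobayashi et la repr\'esentation des domaines sur la boule},
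Bull. Soc. Math. France {\bf 109} (1981), 427--474.

\bibitem{Lup} G.~Lupacciolu, {\it A theorem on holomorphic extension of CR-functions}, Pacific J. Math.
{\bf 124} (1986), 177--191.

\bibitem{MZ} N.~Mir, D.~Zaitsev, {\it Unique jet determination and extension of germs of CR maps into spheres},
Trans. Amer. Math. Soc. {\bf 374} (2021).

\bibitem{NS1} S.~Nemirovski, R.~Shafikov, {\it Uniformization of strictly pseudoconvex domains.~I},
Izv. Math. {\bf 69} (2005), 1189--1202.

\bibitem{NS} S.~Nemirovski, R.~Shafikov, {\it Conjectures of Cheng and Ramadanov}, Russian Math. Surveys
{\bf 61} (2006), 780--782.

\bibitem{SX} N.~Savale, M.~Xiao, {\it K\"ahler--Einstein Bergman metrics on pseudoconvex domains of dimension two},
Duke Math. J. {\bf 174} (2025).

\bibitem{Ya} S.-T.~Yau, {\it Problem section}, Seminar on differential geometry, Ann. of Math. Stud. {\bf 102},
Princeton Univ. Press, 1982, 669--706.

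\bibitem{Yu} Y.~Yuan, {\it Yau's conjecture on smooth Reinhardt domains}, arXiv:2608.23089.

\bibitem{Za} L.~Zalcman, {\it A heuristic principle in complex function theory}, Amer. Math. Monthly
{\bf 82} (1975), 813--817.

\end{thebibliography}

\end{document}
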